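\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title[Critical points of eigenfunctions in convex domains]{A universal bound on the number of critical points of the first five eigenfunctions in convex planar domains}
\author{Claude}
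\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of critical points of a second Dirichlet eigenfunction of a convex planar domain is bounded by an absolute constant. Nothing is assumed on the eccentricity, the symmetry or the smoothness of the domain. The same is true for the $k$-th eigenfunction if $k\le5$, and it is false for $k=6$. For every $k$, the only obstruction to such a bound is an eigenfunction with a closed curve of critical points. We also obtain a bound for solutions of analytic semilinear equations with Morse index at most two. The constants are not explicit, and whether the second eigenfunction always has exactly two critical points remains open.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Om\subset\R^2$ be a bounded convex domain and let $u\in C^2(\Om)\cap C(\overline\Om)$ solve
\begin{equation}\label{PB}
\begin{cases}-\Delta u=f(u)&\text{in }\Om\\ u=0&\text{on }\partial\Om.\end{cases}
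\end{equation}
We ask how far convexity restricts the number of critical points of $u$. Throughout, these are the points of the open set $\Om$ at which $\nabla u=0$.

For positive solutions the answer is often that there is only one. This goes back to Makar-Limanov~\cite{ml} for the torsion function and to Brascamp and Lieb~\cite{bl} for the first eigenfunction. It was proved for semi-stable solutions in~\cite{cc,dgm}, and very recently for all positive solutions of the Lane--Emden equation in~\cite{bcdt}. A small loss of convexity can already produce arbitrarily many maxima~\cite{gg}.

Much less is known when $u$ changes sign, even in the linear case
\begin{equation}\label{EV}
\begin{cases}-\Delta u=\la_k(\Om)u&\text{in }\Om\\ u=0&\text{on }\partial\Om,\end{cases}
\end{equation}
where $\la_1<\la_2\le\la_3\le\dots$ are the Dirichlet eigenvalues. For $k=2$ the nodal set is well understood. It reaches the boundary by the theorems of Melas~\cite{m} and Alessandrini~\cite{a}, lately extended to simply connected domains~\cite{clz} and to convex domains of any dimension~\cite{s}. In long domains it was located by Jerison~\cite{j} and Grieser--Jerison~\cite{gj}. Building on these last two works, De Regibus and Grossi~\cite{dg} proved that the second eigenfunction has exactly two critical points if $\Om$ has {\em large eccentricity}, under some regularity assumptions on the boundary.

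For a general convex domain we know of no upper bound at all. Courant's theorem controls the number of nodal domains, and Euler's formula then controls the critical points lying on the nodal set (see~\cite{ht}). Neither says anything about the other critical points, and on a surface these can be infinitely many and isolated~\cite{bls}. The related count of Neumann domains of the second eigenfunction in~\cite{k} is conditional on the number of critical points. This leads to the following question.

\medskip
(Q) {\em Is the number of critical points of the $k$-th eigenfunction of a convex planar domain bounded in terms of $k$ alone?}
\medskip

Let $n(k)$ be the supremum of the number of critical points of $u$, taken over all bounded convex domains $\Om\subset\R^2$ and all solutions $u\not\equiv0$ of~\eqref{EV}. Our main result identifies the first index at which (Q) fails.

\begin{thm}\label{thm1}
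We have $n(k)<\infty$ for $k\le5$, and $n(6)=\infty$. In particular there is an absolute constant $C$ such that every second Dirichlet eigenfunction of every bounded convex planar domain has at most $C$ critical points.
\end{thm}

The failure at $k=6$ occurs already for analytic domains with positive curvature and for nondegenerate critical points. It comes from the circle of critical points of a radial eigenfunction of the disc. The next theorem shows that, for every $k$, a closed critical curve is the only possible source of unboundedness.

\begin{thm}\label{thm2}
Fix $k$. Let $u_j$ be a $k$-th eigenfunction of a bounded convex domain $\Om_j$, and assume that the number of critical points of $u_j$ (possibly infinite) tends to infinity. Then, up to similarities, constant factors and a subsequence, $\Om_j$ converges to a bounded convex domain $\Om$ and $u_j$ converges uniformly to a $k$-th eigenfunction of $\Om$ whose gradient vanishes on an analytic Jordan curve. Moreover $\la_k(\Om)>\la_5(\Om)$.
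\end{thm}

The method is not restricted to linear equations. Recall that the Morse index of $u$ is the number of negative Dirichlet eigenvalues of $-\Delta-f'(u)$.

\begin{thm}\label{thm3}
Let $f:\R\to\R$ be real analytic with $f(0)=0$, and let $M>0$. There is $C=C(f,M)$ with the following property. If $\Om$ is convex with $\diam\Om\le M$, then every solution $u\not\equiv0$ of~\eqref{PB} with $|u|\le M$ and Morse index at most two has at most $C$ critical points.
\end{thm}

This applies for instance to least energy nodal solutions of $-\Delta u=u^3$, which have Morse index two~\cite{bw}.

Let us be clear about what is not proved. We expect that $n(2)=2$, but we have not been able to show it. Our proofs use compactness and give no value for the constants. For $k=3$ there can be more critical points than nodal domains, see Remark~\ref{triangle}.

The proof examines the three ways in which critical points could accumulate along a sequence of domains. In the {\em interior} we complexify the gradient, and find that accumulation requires a curve of critical points in the limit. At the {\em boundary} no regularity is available, and critical points may appear at any distance from $\partial\Om$. We use a conformal map and the similarity principle to confine them to a bounded number of small discs, in each of which the solution is almost harmonic. Finally the domains may become {\em infinitely long}. Then the natural limit $\sin(\pi y)$ does have a line of critical points, so compactness gives nothing, and we use a topological argument instead. To conclude, we show that a closed critical curve forces at least five eigenvalues to lie below $\la_k$.

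The paper is organized as follows. Section~\ref{s2} contains the interior analysis and the study of critical curves. Section~\ref{s3} deals with the boundary and Section~\ref{s4} with long domains. In Section~\ref{s5} we prove the upper bounds, and in Section~\ref{s6} we treat perturbations of the disc.

\section{Preliminary results}\label{s2}

Solutions are always extended by zero outside their domain. We use the following standard estimate. If $\Om$ is convex, $u=0$ on $\partial\Om$, and $|u|+|\Delta u|\le A$ in $\Om\cap B_2(p)$, then
\begin{equation}\label{lip}
u\text{ is Lipschitz in }B_1(p)\text{ with constant }CA,
\end{equation}
where $C$ is absolute. Indeed, comparison on a half-disc bounded by a supporting line gives $|u|\le CA\dist(\cdot,\partial\Om)$ in $B_{3/2}(p)$, and the interior gradient estimate does the rest.

\begin{defn}\label{conv}
Let $u_j$ solve~\eqref{PB} with $f=f_j$ in a bounded convex domain $\Om_j$. We assume one of the following:
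\begin{itemize}
\item $f_j(t)=\la_jt$ and $\la_j$ converges;
\item $|u_j|\le1$, $f_j(0)=0$, and the $f_j$ are holomorphic and uniformly convergent in a fixed complex neighborhood of $[-1,1]$.
\end{itemize}
We write $(\Om_j,u_j)\to(\Om,u)$ if $\Om$ is a nonempty open convex set, possibly unbounded, $\overline\Om_j\to\overline\Om$ locally in the Hausdorff sense, and $u_j\to u\not\equiv0$ locally uniformly in $\R^2$.
\end{defn}

In this case $u$ solves~\eqref{PB} with $f=\lim f_j$ and is analytic in $\Om$. Suppose that the $u_j$ are locally uniformly bounded and $|u_j(p_j)|=1$ for a bounded sequence $p_j$. Then~\eqref{lip} and Blaschke's selection theorem show that a subsequence converges in this sense.

\begin{lemma}\label{interior}
Let $-\Delta u_j=f_j(u_j)$ in a connected open set $O$, let $u_j\to u$ locally uniformly with $u$ nonconstant, and let $p\in O$. Assume that the $f_j$ are holomorphic and converge uniformly to $f$ in a complex neighborhood of $u(p)$. Then at least one of the following holds:
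\begin{enumerate}
\item[(i)] for large $j$, the number of critical points of $u_j$ in a fixed neighborhood of $p$ is bounded;
\item[(ii)] $f(u(p))\neq0$, and near $p$ the critical set of $u$ is an analytic arc through $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the interior analyticity estimates~\cite{mo}, the $u_j$ extend holomorphically to a fixed ball of $\C^2$ centered at $p$, and they converge uniformly there. In the linear case this also follows from the harmonicity of $u_j(x,y)\cosh(\sqrt{\la_j}\,t)$.

If $\nabla u(p)\ne0$ then (i) is clear. If $p$ is an isolated zero of the holomorphic map $\nabla u$, then for large $j$ the number of zeros of $\nabla u_j$ near $p$ is at most the multiplicity of that zero, and again (i) holds. So assume that $p=0$ is a non-isolated zero of $\nabla u$ in $\C^2$. Then $D^2u(0)$ has rank at most one.

Suppose that $D^2u(0)=0$. Then $f(u(0))=0$, so $|\Delta u|\le C|u-u(0)|$ near $0$. Hence the leading term of $u-u(0)$ is a harmonic polynomial $a(x+iy)^n+\bar a(x-iy)^n$ with $a\ne0$. Its gradient vanishes in $\C^2$ only at the origin. By homogeneity $0$ is then an isolated zero of $\nabla u$, a contradiction.

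So the rank is one, and $f(u(0))=-\Delta u(0)\neq0$. After a rotation $u_{yy}(0)\neq0$, and the equation $u_y=0$ defines a holomorphic graph $y=\eta(x)$, with $\eta$ real for real $x$. The function $u_x(x,\eta(x))$ has a non-isolated zero, so it vanishes identically. This is (ii).
\end{proof}

The domain enclosed by a critical curve solves Schiffer's overdetermined problem. This link is known, see~\cite{jm}, and so is the use of infinitesimal rigid motions to bound the position of a Schiffer eigenvalue, see~\cite{de}. We give a self-contained argument.

\begin{lemma}\label{curve}
Let $\Om$ be bounded and convex, and let $u$ solve~\eqref{PB} with $f$ analytic and $f(0)=0$. Assume that (ii) of Lemma~\ref{interior} holds at some $p\in\Om$. Then $\nabla u$ vanishes on an analytic Jordan curve $\gamma\subset\Om$, and $u$ has Morse index at least three. If moreover $f(t)=\la t$, then $\la>\la_5(\Om)$.
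\end{lemma}

\begin{proof}
Put $c=u(p)$. Since $f(c)\ne0$ we have $c\neq0$, so $Z=\{u=c,\ \nabla u=0\}$ is a compact subset of $\Om$. At each point of $Z$ the Hessian is nonzero. As in the previous proof, $Z$ is therefore locally a point or an analytic arc. Its non-isolated points form a nonempty compact one-dimensional manifold, and we let $\gamma$ be a component of it. Let $D$ be the domain enclosed by $\gamma$, with outer normal $\nu$. By convexity $\overline D\subset\Om$.

The functions $u_x,u_y$ vanish on $\gamma$ and solve the linearized equation. They are linearly independent, because $u$ is nonconstant, analytic and zero on $\partial\Om$. The first Dirichlet eigenvalue of $-\Delta-f'(u)$ in $D$ is simple, so the third one is nonpositive. By strict domain monotonicity the third eigenvalue in $\Om$ is negative.

Now let $f(t)=\la t$. Let $\mathcal K$ be the three-dimensional space of vector fields $K=(a_1-by,\,a_2+bx)$, and put $w_K=K\cdot\nabla u$. On $\gamma$ we have $D^2u=-\la c\,\nu\otimes\nu$. Hence
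\begin{equation}\label{killing}
-\Delta w_K=\la w_K\ \text{ in }\Om,\qquad w_K=0\ \text{ and }\ \partial_\nu w_K=-\la c\,K\cdot\nu\ \text{ on }\gamma.
\end{equation}

\emph{Case 1: $K\cdot\nu\equiv0$ on $\gamma$ for some $K\ne0$.} Then $K$ is a rotation field, and $w_K\equiv0$ by unique continuation. So $u$ is a multiple of $J_0(\sqrt\la\,r)$, where $r$ is the distance from the center of rotation, and $\Om$ is a disc. Since $u$ has a critical circle, it is not the first eigenfunction. Let $j_{m,l}$ be the $l$-th positive zero of $J_m$. The first six eigenvalues of the unit disc are
\begin{equation}\label{disc}
j_{0,1}^2<j_{1,1}^2=j_{1,1}^2<j_{2,1}^2=j_{2,1}^2<j_{0,2}^2,
\end{equation}
and therefore $\la>\la_5(\Om)$.

\emph{Case 2: $K\cdot\nu\not\equiv0$ on $\gamma$ for all $K\neq0$.} By~\eqref{killing}, $\la$ is a Dirichlet eigenvalue of $D$ of multiplicity at least three. Divide $\gamma$ into three arcs, and choose $K\ne0$ such that $K\cdot\nu$ has zero integral on the first two. Since $\operatorname{div}K=0$, it has zero integral on the third as well. Being analytic and nontrivial, $K\cdot\nu$ changes sign inside each arc, hence at least four times on $\gamma$.

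So $w_K$ has alternating signs in $D$ near four points of $\gamma$ taken in cyclic order. By the Jordan curve theorem it has at least three nodal domains in $D$, and Courant's theorem gives $\la>\la_2(D)$. In view of the multiplicity, $\la\ge\la_5(D)>\la_5(\Om)$.
\end{proof}

\section{The asymptotic behavior near the boundary}\label{s3}

In this section we show that critical points cannot accumulate in large numbers at the boundary. Zeros of $u_j$ are understood to lie in $\Om_j$. We write $\Sigma=\R\times(0,1)$.

\begin{prop}\label{bdry}
Let $(\Om_j,u_j)\to(\Om,u)$ and $p_0\in\partial\Om$.
\begin{enumerate}
\item[(i)] There are $\delta>0$ and a subsequence along which the number of critical points of $u_j$ in $B_\delta(p_0)$ is bounded.
\item[(ii)] If $u$ has no zeros in $\Om$ near $p_0$, then $p_0$ is not a limit point of zeros or of critical points of the $u_j$.
\item[(iii)] If $\Om=\Sigma$, $u=x\sin(\pi y)$ and $p_0\in\{(0,0),(0,1)\}$, then $p_0$ is not a limit point of critical points of the $u_j$. Moreover, if $q_j\to p_0$ are zeros of $u_j$, then $\nabla u_j(q_j)/|\nabla u_j(q_j)|\to(1,0)$.
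\end{enumerate}
\end{prop}

It suffices to prove each claim along a further subsequence of an arbitrary subsequence, so we extract subsequences freely.

The potentials $V_j=f_j(u_j)/u_j$ are uniformly bounded near $p_0$. For small $R$, the solution of $\Delta h_j+V_jh_j=0$ in $B_{2R}(p_0)$ with boundary value $1$ satisfies $\frac12\le h_j\le2$. We may assume that $h_j\to h$ in $C^1(\overline{B_R(p_0)})$. Put $G_j=\Om_j\cap B_R(p_0)$. Then
\begin{equation}\label{div}
\operatorname{div}\big(h_j^2\,\nabla(u_j/h_j)\big)=0\quad\text{in }G_j.
\end{equation}
We use the coordinate $z=s+it$ in the upper half-plane, and we write $B_\rho^+=\{|z|<\rho,\ t>0\}$.

\begin{lemma}\label{conformal}
There are conformal maps $\Phi_j$ of the upper half-plane onto $G_j$ and constants $\alpha>0$, $q>2$, $C$ with the following properties. The maps $\Phi_j$ converge uniformly to a conformal map $\Phi$ onto $\Om\cap B_R(p_0)$ with $\Phi(0)=p_0$. For large $j$ they send $(-1,1)$ into $\partial\Om_j\cap B_{R/2}(p_0)$, and
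\[
t\,|\Phi_j'(z)|\le Ct^\alpha\ \text{ in }B_1^+,\qquad \|\Phi_j'\|_{L^q(B_1^+)}\le C.
\]
For every $\rho>0$ there is $\delta>0$ such that $\Om_j\cap B_\delta(p_0)\subset\Phi_j(B_\rho^+)$ for large $j$.
\end{lemma}

\begin{proof}
For large $j$ the convex sets $G_j$ contain a fixed disc $B_r(a)$. Let $\Psi_j:\D\to G_j$ be the Riemann map with $\Psi_j(0)=a$ and $\Psi_j'(0)>0$. Fix $\zeta\in\D$ and put $d=\dist(\Psi_j(\zeta),\partial G_j)$.

The distance to $\partial G_j$ is concave, so it is at least $(1-\tau)r+\tau d$ at the point $(1-\tau)a+\tau\Psi_j(\zeta)$. The hyperbolic density of $G_j$ is at most twice the reciprocal of this distance. Integrating along the segment gives
\[
\log\frac1{1-|\zeta|}\le C+C\log^+\frac1d.
\]
By Koebe's theorem it follows that $(1-|\zeta|)|\Psi_j'(\zeta)|\le4d\le C(1-|\zeta|)^\alpha$ for some $\alpha\in(0,1)$.

The image of each circle $|\zeta|=\varrho$ is no longer than $\partial G_j$, whose length is at most $2\pi R$. So the integral of $|\Psi_j'|^q$ over that circle is at most $C(1-\varrho)^{-(1-\alpha)(q-1)}$. This is integrable in $\varrho$ for $q$ slightly larger than $2$.

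The $\Psi_j$ are also uniformly H\"older continuous. By Carath\'eodory's theorems~\cite{po} they converge uniformly on $\overline\D$ to the Riemann map of $\Om\cap B_R(p_0)$, which is a homeomorphism of the closures. It remains to compose with a suitable fixed M\"obius map.
\end{proof}

Set $F_j=(u_j/h_j)\circ\Phi_j$ and $F=(u/h)\circ\Phi$ in $B_1^+$, and extend them to $B_1$ as odd functions of $t$. The next lemma is an application of the similarity principle of Bers and Vekua~\cite{v}, a classical tool for counting critical points in the plane (compare~\cite{a87}).

\begin{lemma}\label{factor}
There are an integer $m\ge0$, a radius $\rho>0$ and points $z_{j,1},\dots,z_{j,m}\to0$, symmetric as a set about the real axis, such that
\begin{equation}\label{fact}
\partial_zF_j(z)=M_j(z)\prod_{l=1}^m(z-z_{j,l})\quad\text{in }B_\rho.
\end{equation}
Here $M_j\to M$ uniformly, and $M$ is continuous and has no zeros in $\overline B_\rho$. Moreover $M(0)$ is purely imaginary and
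\begin{equation}\label{lead}
F(z)=\tfrac2{m+1}\re\big(M(0)z^{m+1}\big)+o(|z|^{m+1}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma_j$ be the even extension of $(h_j\circ\Phi_j)^2$. By~\eqref{div} and conformal invariance, $\operatorname{div}(\sigma_j\nabla F_j)=0$ weakly in $B_1$. By Lemma~\ref{conformal}, $\log\sigma_j$ is bounded in $W^{1,q}(B_1)$ with $q>2$. So the $F_j$ are locally bounded in $C^{1,\beta}$, for some $\beta>0$, and in $W^{2,q}$.

Since $\Delta F_j=-\nabla\log\sigma_j\cdot\nabla F_j$, the function $g_j=\partial_zF_j$ satisfies $\partial_{\bar z}g_j=A_jg_j$ in $B_{1/2}$, with $A_j$ bounded in $L^q$. The Cauchy transforms $S_j$ of $A_j\mathbf 1_{B_{1/2}}$ are bounded in a H\"older norm, and $H_j=e^{-S_j}g_j$ is holomorphic. We may assume that $S_j\to S$ and $H_j\to H$ uniformly, so that $\partial_zF=e^SH$.

We have $H\not\equiv0$, because $u$ is analytic, nontrivial and zero on $\partial\Om$. Let $m$ be the order of $H$ at $0$. Hurwitz's theorem gives~\eqref{fact}, and the symmetry of the zeros follows from the oddness of $F_j$. Integrating $\partial_zF=M(z)z^m$ gives~\eqref{lead}. Finally $M(0)$ is imaginary because $F=0$ on the real axis.
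\end{proof}

\begin{proof}[Proof of Proposition~\ref{bdry}]
\emph{Step 1: location of the critical points.} Integrating~\eqref{fact} vertically from the real axis, we find
\begin{equation}\label{size}
|F_j(z)|\le Ct\prod_{l=1}^m\big(|z-z_{j,l}|+t\big)\quad\text{in }B_\rho^+.
\end{equation}
Let $\Phi_j(z)$ be a critical point of $u_j$. There $\nabla(u_j/h_j)=-(u_j/h_j)\nabla\log h_j$, so $|\partial_zF_j(z)|\le C|F_j(z)||\Phi_j'(z)|$. By~\eqref{fact}, \eqref{size} and Lemma~\ref{conformal},
\[
\prod_{l=1}^m\frac{|z-z_{j,l}|}{|z-z_{j,l}|+t}\le Ct^\alpha.
\]
Decrease $\rho$ so that $C\rho^\alpha<5^{-m}$. Then $m\ge1$ and $|z-z_{j,l}|<t/4$ for some $l$. Consequently
\begin{equation}\label{discs}
\im z_{j,l}>0\quad\text{and}\quad|z-z_{j,l}|<\tfrac13\im z_{j,l}\quad\text{for some }l.
\end{equation}

\emph{Step 2: proof of (i).} By~\eqref{discs} it is enough to bound the number of critical points coming from one disc $|z-z_j|<t_j/3$, where $z_j=z_{j,l}$ for a fixed $l$ and $t_j=\im z_j>0$. Put
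\[
d_j=t_j|\Phi_j'(z_j)|,\qquad e_j=t_j\prod_{i=1}^m\big(|z_j-z_{j,i}|+t_j\big).
\]
Both tend to zero. For $\zeta\in\D$ define
\[
\tilde\Phi_j(\zeta)=\frac{\Phi_j(z_j+t_j\zeta)-\Phi_j(z_j)}{d_j},\qquad\tilde F_j(\zeta)=\frac{F_j(z_j+t_j\zeta)}{e_j}.
\]
By Koebe's theorem we may assume that $\tilde\Phi_j$ converges locally uniformly to a univalent map $\tilde\Phi$. The $\tilde F_j$ are bounded by~\eqref{size}, and by~\eqref{fact} we may assume that
\[
\partial_\zeta\tilde F_j\longrightarrow M(0)\prod_{i=1}^m(a_i+b_i\zeta),\qquad |a_i|+|b_i|=1.
\]
This polynomial is not zero, so $\tilde F_j$ converges to a nonconstant function $\tilde F$.

It follows that $\tilde u_j(\xi)=u_j(\Phi_j(z_j)+d_j\xi)/e_j$ converges locally uniformly in $\tilde\Phi(\D)$ to the nonconstant function $h(p_0)\,\tilde F\circ\tilde\Phi^{-1}$. It solves $-\Delta\tilde u_j=\tilde f_j(\tilde u_j)$, where $\tilde f_j(\tau)=d_j^2f_j(e_j\tau)/e_j$ tends to zero locally uniformly in $\C$. So alternative (ii) of Lemma~\ref{interior} never occurs. Hence $\tilde u_j$ has a bounded number of critical points in the compact set $\tilde\Phi(\{|\zeta|\le\frac12\})$, which contains $\tilde\Phi_j(\{|\zeta|\le\frac13\})$ for large $j$.

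\emph{Step 3: proof of (ii).} If $m\ge1$, then $F$ changes sign in every $B_r^+$ by~\eqref{lead}. So $m=0$, and by Step 1 there are no critical points near $p_0$. Moreover $\partial_tF_j=-2\im M_j$ stays away from zero near the origin, so $F_j\ne0$ there for $t>0$.

\emph{Step 4: proof of (iii).} By reflection we may take $p_0=(0,0)$. The map $\Phi$ extends analytically across $0$ with $\Phi'(0)>0$, so $F=c\,st+O(|z|^3)$ with $c>0$. By~\eqref{lead}, $m=1$ and $M(0)=-ic/2$. The single point $z_j=z_{j,1}$ is real by symmetry, so~\eqref{discs} excludes critical points near $p_0$.

As $z\to0$ and $j\to\infty$, formula~\eqref{fact} and a vertical integration give
\[
\nabla F_j=c\,(t,\,s-z_j)+o(|z-z_j|),\qquad F_j=c\,t(s-z_j)+o(t|z-z_j|).
\]
At $z=\Phi_j^{-1}(q_j)$ we have $F_j=0$. Hence $s-z_j=o(t)$, and the direction of $\nabla F_j(z)$ tends to $(1,0)$. Since $u_j(q_j)=0$, the direction of $\nabla u_j(q_j)$ is that of $\nabla F_j(z)$ rotated by $\arg\Phi_j'(z)$.

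It remains to see that this angle tends to zero. Since $G_j$ is convex, $\arg\Phi_j'$ is the Poisson integral of the tangent angle of $\partial G_j$ (the Schwarz--Christoffel formula). This angle is a nondecreasing function of $s$, with jumps less than $\pi$ and total increase at most $2\pi$. For $|s|<1$ it describes the graph of a convex function tending locally uniformly to zero. So, with the right branch, it tends to zero uniformly there. Thus $|\arg\Phi_j'(z)|\le o(1)+C|z|$.
\end{proof}

\section{The topological argument in long domains}\label{s4}

In this section $-\Delta u=\la u$ in $\Om$, $u=0$ on $\partial\Om$ and $u\not\equiv0$. We call $\Om$ {\em normalized} if it is contained in $\Sigma$ and its minimal width is $1$. Then $\la>\pi^2$, and $\overline\Om$ contains a vertical chord of length $1$. Our aim is the following auxiliary result. For $k=2$ it gives the count of~\cite{dg} with no assumption on the boundary, which is essential for Theorem~\ref{thm1}.

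\begin{prop}\label{long}
There is $\eps_0>0$ such that, if $\Om$ is normalized and $\la<\pi^2+\eps_0$, then each nodal domain of $u$ contains exactly one critical point, and there are no others.
\end{prop}

The first lemma holds in every bounded convex domain. The idea of comparing with an explicit solution that has a third order contact is borrowed from Chen and Huang~\cite{ch}.

\begin{lemma}\label{line}
Let $p$ be a critical point in a nodal domain $D$ where $u>0$, and suppose that $p$ is not a nondegenerate local maximum. Then there is a line $\ell$ with $\dist(p,\ell)\le\pi/(2\sqrt\la)$ which contains two points of $D$ and a zero of $u$ between them.
\end{lemma}

\begin{proof}
We may assume that $p=0$, $u(0)=1$ and $D^2u(0)=\operatorname{diag}(a^2,-b^2)$, where $a\ge0$ and $b^2=\la+a^2$. Put
\[
w=u-\cosh(ax)\cos(by),\qquad S=\{|y|<\pi/(2b)\},\qquad G=\Om\cap S.
\]
Then $-\Delta w=\la w$ in $\Om$. Every bounded open subset of $S$ has first eigenvalue larger than $b^2\ge\la$. Therefore:
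\begin{equation}\label{mp}
\text{there is no nonempty open }N\subset G\text{ with }w\ne0\text{ in }N\text{ and }w=0\text{ on }\partial N.
\end{equation}

We have $w\not\equiv0$, since $\partial\Om$ is not contained in a union of parallel lines. As $w$ vanishes to order at least three at $0$, there are three short segments from $0$ on which $w>0$ away from $0$, separated by segments on which $w<0$.

Each of the three positive segments lies in a component of $\{w>0\}\cap G$, and this component is contained in $D$. By~\eqref{mp} it reaches a point of $\partial G$ where $w>0$. Since $w\le0$ on $\partial\Om\cap\overline S$, that point belongs to $D\cap\partial S$. Two of the three points obtained in this way lie on the same component $\ell$ of $\partial S$.

Suppose that $u>0$ on the (possibly degenerate) segment joining these two points. On $\ell$ we have $w=u$. So we can construct a Jordan curve in $\overline G$ which passes through $0$ along two of the positive segments, and on which $w>0$ except at $0$. It encloses a component of $\{w<0\}$. This component lies in the convex set $G$, against~\eqref{mp}.
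\end{proof}

Next we describe $u$ near its nodal set. For $k=2$ the limit below was found in~\cite{dg}, using the estimates of~\cite{gj}. We need a proof valid for every $k$. Case 1 uses Carleman's classical differential inequality.

\begin{lemma}\label{limit}
Let $\Om_j$ be normalized, let $\la_j\to\pi^2$, and let $q_j=(x_j,y_j)\in\Om_j$ be a zero of $u_j$. Translate horizontally so that $x_j=0$. Then, up to constant factors and a subsequence, $(\Om_j,u_j)\to(\Sigma,\,x\sin(\pi y))$.
\end{lemma}

\begin{proof}
We first use a different translation. Let $m_j(x)=\max_y|u_j(x,y)|$. Move a maximum point of $m_j(x)e^{-|x-x_j|}$ to $x=0$, and normalize $m_j(0)=1$. Then
\[
|u_j(x,y)|\le e^{|x-x_j|-|x_j|}\le e^{|x|}.
\]
Along a subsequence $(\Om_j,u_j)\to(\Om,u)$ and $x_j\to x_\infty\in[-\infty,\infty]$. We have $|u|\le e^{|x|}$, and
\begin{equation}\label{decay}
|u|\le e^{\mp x}\quad\text{if }x_\infty=\pm\infty.
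\end{equation}
By~\eqref{lip}, $\nabla u$ satisfies the same bounds up to a constant. Since $\la_j\to\pi^2$, the diameters of the $\Om_j$ tend to infinity, so $\Om$ is unbounded. Thus either $\Om$ is a horizontal strip, or $x$ is bounded on one side in $\Om$.

\emph{Case 1: $x$ is bounded on one side in $\Om$, say from below.} We show that this cannot happen. By convexity $x_\infty\ne-\infty$. Let $v$ be $u^+$ or $u^-$, with $v\not\equiv0$, and put
\[
I_v(\tau)=\int_{\{x<\tau\}}\big(|\nabla v|^2-\pi^2v^2\big).
\]
Testing the equation with $v$ times a cut-off in $x$, we get for almost every $\tau$
\[
I_v(\tau)=\int_0^1vv_x\,dy,\qquad I_v'(\tau)=\int_0^1\big(v_x^2+v_y^2-\pi^2v^2\big)\,dy\ge\int_0^1v_x^2\,dy,
\]
where the integrals are taken at $x=\tau$. So $I_v$ is nondecreasing and positive for large $\tau$. By~\eqref{decay} this excludes $x_\infty=+\infty$.

Hence a subsequence of $q_j$ converges to a point of $\overline\Om$. By Proposition~\ref{bdry}(ii) and the strong maximum principle, $u$ changes sign. For each $\tau$, one of $u^\pm(\tau,\cdot)$ vanishes on at least half of $(0,1)$. For that function $v$ we have $\int v_y^2\ge4\pi^2\int v^2$, and so
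\[
I_v'\ge\int_0^1\big(v_x^2+3\pi^2v^2\big)\,dy\ge2\sqrt3\,\pi I_v.
\]
It follows that $I_{u^+}I_{u^-}\ge ce^{2\sqrt3\pi\tau}$ for large $\tau$. This contradicts the bound $I_{u^\pm}\le Ce^{2\tau}$.

\emph{Case 2: $\Om=\R\times(a,a+H)$ with $H\le1$.} Expand $u$ in a sine series in $y$. The coefficient of order $n\ge2$ is a combination of exponentials with rate at least $\sqrt3\pi>1$, so it vanishes. Thus
\[
u=c(x)\sin\frac{\pi(y-a)}H,\qquad c''=\kappa^2c,\qquad\kappa=\pi\sqrt{H^{-2}-1}.
\]

Suppose that $H<1$. Then the vertical chords of length $1$ of $\overline\Om_j$ escape to infinity, say to the left. Fix $\tau\in\R$. The height of $\Om_j$ is a concave function of $x$, so for large $j$ it is nonincreasing for $x\ge\tau$. Using the supporting lines at $x=\tau$, we see that $\Om_j\cap\{x>\tau\}$ lies in a strip of width $H+o(1)$. Let $\phi_j$ be the cosine of $\sqrt{\la_j}$ times the distance from the middle line of that strip. It solves the same equation as $u_j$ and is bounded below on the strip by a positive constant.

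The maximum principle for $u_j/\phi_j$ gives $|u_j|\le Cm_j(\tau)$ for $x>\tau$. So $c$ is bounded on $(0,\infty)$, that is $c=Ae^{-\kappa x}$, and we may take $A>0$. By~\eqref{decay}, $x_\infty\neq-\infty$, and we can choose $\tau$ less than all the $x_j$. By Proposition~\ref{bdry}(ii), $u_j>0$ on the open chord $x=\tau$ for large $j$. The maximum principle now gives $u_j(q_j)>0$, a contradiction.

Hence $H=1$, and $c$ is a nonzero affine function. By~\eqref{decay} $x_\infty$ is finite, and by Proposition~\ref{bdry}(ii) $c(x_\infty)=0$. This is the claim.
\end{proof}

\begin{cor}\label{box}
There is $\eps_0>0$ with the following property. Let $\Om$ be normalized, $\la<\pi^2+\eps_0$, and let $q=(x_q,y_q)\in\Om$ be a zero of $u$. Then, after replacing $u$ by $-u$ if necessary, in $\Om\cap\{|x-x_q|\le3\}$:
\begin{enumerate}
\item[(a)] $u$ has no critical points;
\item[(b)] $u_x>|u_y|$ at every zero of $u$;
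\item[(c)] $u>0$ on the chord $x=x_q+1$.
\end{enumerate}
\end{cor}

\begin{proof}
Otherwise Lemma~\ref{limit} gives a sequence converging to $x\sin(\pi y)$, together with points where (a), (b) or (c) fails. We may assume that these points converge in $[-3,3]\times[0,1]$. A limit in $\Sigma$ is excluded by $C^1$ convergence. A limit on $\partial\Sigma$ is excluded by Proposition~\ref{bdry}(ii) and (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{long}]
By (a) there are no critical points on the nodal set. Let $D$ be a nodal domain, say with $u>0$. Suppose that $p=(x_p,y_p)\in D$ is a critical point but not a nondegenerate maximum. Let $\ell$ be given by Lemma~\ref{line}, so that $\dist(p,\ell)<\frac12$, and let $p_1,p_2\in D\cap\ell$ be separated by a zero of $u$. Let $q$ be the first zero met on going from $p_1$ to $p_2$.

If $\ell$ makes an angle of at least $\pi/4$ with the $x$-axis, then
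\[
|x_p-x_q|\le|y_p-y_q|+\sqrt2\dist(p,\ell)<2.
\]
This contradicts (a).

If the angle is less than $\pi/4$, we may assume that $p_1$ lies to the left of $p_2$. By (b), the derivative of $u$ along $\ell$ at $q$ is nonzero and has the sign of $u_x(q)$. It must be negative, so Corollary~\ref{box} holds at $q$ for $-u$. By (c), the connected set $D$ lies in $\{x<x_q+1\}$. By (b), $u$ is then strictly decreasing along $\ell$ at each of its zeros between $q$ and $p_2$. Hence $u(p_2)<0$, again a contradiction.

So every critical point in $D$ is a nondegenerate maximum. The positive superlevel sets of $u$ in $D$ are compact, and therefore the ascending gradient flow carries each point of $D$ to one of these maxima. Their basins are open and disjoint. Since $D$ is connected, there is exactly one.
\end{proof}

\section{Proof of the upper bounds}\label{s5}

\begin{prop}\label{main}
Let $(\Om_j,u_j)\to(\Om,u)$ with $\Om$ bounded, and suppose that the number of critical points of $u_j$ tends to infinity. Then the conclusions of Lemma~\ref{curve} hold for $u$.
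\end{prop}

\begin{proof}
By repeated subdivision and a diagonal argument, we find $p_0\in\overline\Om$ and a subsequence along which the number of critical points in $B_\delta(p_0)$ tends to infinity for every $\delta>0$. Proposition~\ref{bdry}(i), applied to this subsequence, shows that $p_0\notin\partial\Om$. So (ii) of Lemma~\ref{interior} holds at $p_0$, and Lemma~\ref{curve} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Normalize $\Om_j$, and assume that $\max|u_j|=|u_j(0,y_j)|=1$ for some $y_j$. The set $\overline\Om_j$ contains a triangle with a vertical side of length $1$ and with horizontal extent $L_j\ge\frac12(\diam\Om_j-1)$. For each $\eps\in(0,1)$, this triangle contains a rectangle with sides $\eps L_j$ and $1-\eps$.

If $\diam\Om_j\to\infty$ along a subsequence, domain monotonicity therefore gives $\la_k(\Om_j)\to\pi^2$. By Proposition~\ref{long} and Courant's theorem, $u_j$ then has at most $k$ critical points for large $j$, against our assumption.

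So the diameters are bounded. Since the width is $1$, a subsequence of $\Om_j$ converges to a bounded convex domain $\Om$. Eigenvalues are continuous under Hausdorff convergence of convex domains~\cite[Section~2.3]{h}, so $\la_k(\Om_j)\to\la_k(\Om)$. Along a further subsequence $(\Om_j,u_j)\to(\Om,u)$, where $u$ is a $k$-th eigenfunction. Proposition~\ref{main} concludes the proof.
\end{proof}

The inequality $\la_k(\Om)>\la_5(\Om)$ is impossible for $k\le5$. So Theorem~\ref{thm2} proves the first part of Theorem~\ref{thm1}.

\begin{proof}[Proof of Theorem~\ref{thm3}]
Suppose that $U_j$ are solutions in $\Om_j$ as in the statement, and that the number of their critical points tends to infinity. Put $\eps_j=\max|U_j|$, $u_j=U_j/\eps_j$ and $f_j(t)=f(\eps_jt)/\eps_j$. Along a subsequence $\eps_j$ converges in $[0,M]$, and $f_j$ converges uniformly in a complex neighborhood of $[-1,1]$. If $\eps_j\to0$, the limit is $f'(0)t$.

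After translations, a subsequence satisfies $(\Om_j,u_j)\to(\Om,u)$ with $\Om$ bounded. By Proposition~\ref{main}, the linearized quadratic form at $u$ is negative definite on a three-dimensional subspace of $C_c^\infty(\Om)$. Since $f_j'(u_j)=f'(U_j)$, the same holds for $U_j$ when $j$ is large. This contradicts the bound on the Morse index.
\end{proof}

\section{Convex perturbations of the disc: end of the proof of Theorem~\ref{thm1}}\label{s6}

We show that $n(6)=\infty$. Let $\mu=j_{0,2}$. By~\eqref{disc}, $\mu^2$ is the sixth eigenvalue of the unit disc, and it is simple. Its eigenfunction $U(r)=J_0(\mu r)$ satisfies $U'(r_0)=0$ and $U''(r_0)\neq0$ at $r_0=j_{1,1}/\mu<1$.

Fix an integer $N\ge6$ and consider, in polar coordinates,
\[
\Om_\eps=\{r<1+\eps\cos N\theta\}.
\]
For small $\eps$ this domain has an analytic boundary with positive curvature. Its sixth eigenvalue and eigenfunction depend smoothly on $\eps$. The derivative of the eigenvalue at $\eps=0$ vanishes, because $\cos N\theta$ has mean zero. Hence, with a suitable normalization,
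\[
u_\eps=U(r)-\eps\,U'(1)\frac{J_N(\mu r)}{J_N(\mu)}\cos N\theta+O(\eps^2)\quad\text{in }C^3_{\rm loc}(\D).
\]
Here $U'(1)\neq0$, and $J_N>0$ on $(0,\mu]$ because $\mu<6\le N<j_{N,1}$.

By the implicit function theorem, near $r=r_0$ the equation $\partial_ru_\eps=0$ defines a closed curve $r=r_\eps(\theta)=r_0+O(\eps)$. Along this curve
\[
u_\eps(r_\eps(\theta),\theta)=U(r_0)+\eps A\cos N\theta+O(\eps^2)\quad\text{in }C^2,\qquad A\neq0.
\]
For small $\eps\neq0$ this function of $\theta$ has exactly $2N$ critical points, all nondegenerate. Since $\partial_{rr}u_\eps\ne0$ on the curve, they are nondegenerate critical points of $u_\eps$. As $N$ is arbitrary, $n(6)=\infty$. \qed

\begin{rmk}\label{triangle}
The conclusion of Proposition~\ref{long} can fail for $k=3$. On the triangle $0<x<y<\pi$ the third eigenfunction is
\[
u=\sin3x\sin2y-\sin2x\sin3y,\qquad\la_3=13.
\]
It is even with respect to the axis $(\frac\pi2-\tau,\frac\pi2+\tau)$, on which it equals $\sin5\tau-\sin\tau$. At the first positive maximum of this function, the equation shows that the second derivative of $u$ across the axis is $\frac12(25\sin\tau-\sin5\tau)>0$. So $u$ has a saddle point inside a nodal domain.
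\end{rmk}

\end{document}
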